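# In Warped Products, Stable Spheres Minimize Perimeter

Claude

*Autonomous unpublished manuscript*

## Abstract

For a rotationally symmetric metric $dr^2+\varphi(r)^2g_{\mathbf S^{n-1}}$ with $\varphi'>0$, in any dimension, the balls about the center are all isoperimetric if and only if their boundaries are all stable, that is, if and only if $\varphi'^2-\varphi\varphi''\le 1$. The same condition suffices when the sphere is replaced by any link satisfying the Lévy–Gromov inequality. We also treat equality, bound the deficit quadratically, and show that stability no longer suffices once densities are allowed.

# 1. Introduction

Morgan's theorem on small isoperimetric regions in polytopes [M1] rests on a fact about cones: over a link of Ricci curvature at least that of the unit sphere, balls about the apex minimize perimeter ([MR], [M1, Thm. 3.3]). A cone is the warped product $dr^2+\varphi(r)^2g_N$ with $\varphi(r)=r$. The question behind this result is for which warping functions $\varphi$ the centered balls minimize.

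For a round link there is an evident necessary condition. The centered spheres must be stable, which means

$$\varphi'^2-\varphi\varphi''\le 1. \tag{S}$$

Sufficiency has been proved under various further hypotheses.

- On surfaces it is enough that the Gauss curvature decrease ([BC], [MHH], [Ri]).
- Bray and Morgan ([Bra], [BM]) treat nonpositive radial and nonnegative tangential curvature, which includes Schwarzschild space.
- Brendle [Bre] classifies embedded hypersurfaces of constant mean curvature when the scalar curvature is nonincreasing. That hypothesis cannot be dropped from his classification.
- Montiel [Mon] classifies the star-shaped ones under (S).
- Guan, Li, and Wang [GLW] prove the isoperimetric inequality for radial graphs under (S) and the extra condition $\varphi'^2-\varphi\varphi''\ge0$.

For Euclidean space with a radial density, the analogous question was the Log-Convex Density Conjecture, proved by Chambers [C]. Morgan's generalized form of that conjecture (see [DH]) predicts that stability suffices for any pair of smooth radial densities on volume and perimeter. Rotationally symmetric metrics, being conformally flat, are its Riemannian case. Theorem 3.3 settles that case whenever the spheres grow:

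> *In a rotationally symmetric manifold of any dimension with $\varphi'>0$, the centered balls all minimize perimeter for their volumes if and only if the centered spheres are all stable.*

Nothing is assumed about the shape of competitors, the sign of the curvature, or the monotonicity of the scalar curvature. The center may be a smooth point, a conical tip, or a horizon. Sufficiency holds for every link obeying the Lévy–Gromov inequality, including spherical polytopes. For general densities the prediction is false (3.9).

**1.1. The proof.** Let $K=(1-\varphi'^2)/\varphi^2$. Condition (S) says that $K$ is nonincreasing. Fix a centered ball $B$, and let $k$ be the value of $K$ on $\partial B$.

(1) Symmetrization reduces the problem to a round link (Lemma 2.2).

(2) Inside $B$, replace $K$ by the constant $k$, keeping the area of each centered sphere. This lowers perimeter. It also lowers the volume that a competitor omits from $B$, so the competitor now has at least the volume of $B$ (Theorem 3.2).

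(3) The new metric has sectional curvature at most $k$, and in it $B$ is a ball of constant curvature $k$. It remains to prove the isoperimetric inequality of the space form for the new metric (Theorem 2.4).

(4) If that inequality failed, there would be a sphere of revolution of constant mean curvature with too little area. An intrinsic total curvature identity rules this out (Lemma 2.3).

**1.2. Scope.** We need $\varphi'>0$, so closed manifolds are not covered (3.10). For $k\le0$, Theorem 2.4 is a symmetric special case of the generalized Cartan–Hadamard inequality, and we claim no novelty for that case. Convex hypersurfaces and Schwarzschild space require $k>0$.

**1.3. Sources.** Step (1) is due to Ros [Ros] and Morgan [M1]. Comparing with a model fitted to one sphere is the idea of Bray [Bra] and Bray–Morgan [BM]. Their comparison must hold on both sides of the sphere, whereas step (2) changes only the inside. Deriving an isoperimetric inequality from a total curvature bound on minimizers is Kleiner's method [K]; see also [GS].

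# 2. Curvature Bounded Above

**2.1. Definitions.** Throughout, $n=m+1\ge2$. We write $|E|$ for volume and $P(E)$ for perimeter. Mean curvature is the sum of the principal curvatures.

Let $N$ be an $m$-dimensional Riemannian manifold of finite volume, not necessarily complete. Consider $M=(a,b)\times N$ with the metric $dr^2+\varphi(r)^2g_N$, where $\varphi$ is smooth, $\varphi>0$, and $\varphi'>0$. Using $\rho=\varphi(r)\in(\rho_-,\rho_+)$ as coordinate, the metric becomes

$$g=\frac{d\rho^2}{1-K(\rho)\rho^2}+\rho^2g_N,\qquad K=\frac{1-\varphi'^2}{\varphi^2}. \tag{1}$$

Primes on $K$ denote derivatives in $\rho$. Put $K_{\rm rad}=-\varphi''/\varphi$. Then

$$K_{\rm rad}=K+\tfrac12\rho K'=\frac{(\rho^2K)'}{2\rho},\qquad \varphi'^2-\varphi\varphi''=1+\tfrac12\rho^3K'. \tag{2}$$

If $N=\mathbf S^m$, every sectional curvature lies between $K$ and $K_{\rm rad}$. For any $N$, the slice at $\rho$ has mean curvature $m\sqrt{\rho^{-2}-K}>0$. Write $B(R)=\{\rho<R\}$.

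Let $I_N(t)$ be the infimum of $P(A)/|N|$ over sets $A\subset N$ with $|A|=t|N|$. We call $N$ *admissible* if $I_N\ge I_{\mathbf S^m}$. By the Lévy–Gromov inequality, closed connected manifolds of dimension $m\ge2$ with Ricci curvature at least $m-1$ are admissible. As in [M1], we weight volume and perimeter by a constant so that $|N|=|\mathbf S^m|$. This does not affect which regions minimize.

Let $I_k(v)$ be the area of the sphere enclosing volume $v$ in the simply connected $n$-dimensional space form of curvature $k$. If $k>0$ and $v$ exceeds the volume of a hemisphere, let $I_k(v)$ be the area of the equator. Then $I_k$ is nondecreasing, concave, and $C^1$ on $(0,\infty)$. With $h=I_k'(v)/m\ge0$, we have

$$h^2+k>0,\qquad I_k(v)=|\mathbf S^m|\,(h^2+k)^{-m/2}. \tag{3}$$

**2.2. Symmetrization Lemma** ([Ros, Thm. 3.7], [M1, Thm. 3.2], [MHoH]). *Let $N$ be admissible and let $E\subset M$ have finite perimeter. Let $E^*\subset(a,b)\times_\varphi\mathbf S^m$ be the set whose slices are caps about a fixed point of $\mathbf S^m$, with the same volumes as the slices of $E$. Then $P(E^*)\le P(E)$.*

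*Remark.* We recall the reason. Let $f(r)$ be the volume fraction of the slice of $E$. Separating the radial and tangential parts of the normal gives

$$P(E)\ \ge\ |\mathbf S^m|\int\varphi^m\sqrt{|Df|^2+\varphi^{-2}I_N(f)^2\,dr^2},$$

with equality for caps in $\mathbf S^m$. Completeness of $N$ plays no role.

In the rest of this section $N=\mathbf S^m$ and $K$ is constant near $\rho=0$, so that (1) is a metric on a ball of $\mathbf R^n$. The group $O(m)$ acts by isometries fixing an *axis* through the origin.

**2.3. Lemma.** *Let $m\ge2$, and let the metric be smooth with sectional curvature at most $k$. Let $\Sigma$ be a smooth, closed, connected, embedded $O(m)$-invariant hypersurface that meets the axis. Suppose $\Sigma$ has constant mean curvature $mh$, where $h\ge0$ and $h^2+k>0$. Then*

$$|\Sigma|\ \ge\ |\mathbf S^m|\,(h^2+k)^{-m/2}.$$

*If equality holds, then at the points of $\Sigma$ on the axis, planes tangent to $\Sigma$ have ambient sectional curvature $k$.*

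*Proof.* The quotient $\Sigma/O(m)$ is an arc with both ends on the axis. So the induced metric is $ds^2+y(s)^2g_{\mathbf S^{m-1}}$ for $0\le s\le\ell$, with $y>0$ in the interior, $y'(0)=1$, and $y'(\ell)=-1$. Define

$$\omega=-\frac{y''}{y}\left(\frac{(1-y'^2)_+}{y^2}\right)^{(m-2)/2},$$

where the second factor is $1$ if $m=2$. Substituting $z=y'$ gives

$$\int_\Sigma\omega=|\mathbf S^{m-1}|\int_{-1}^1(1-z^2)^{(m-2)/2}\,dz=|\mathbf S^m|. \tag{1}$$

It therefore suffices to prove that $\omega\le(h^2+k)^{m/2}$. We may work at a point where $\omega>0$.

Let $x$ be the principal curvature along the orbits, which has multiplicity $m-1$. The principal curvature along the meridian is then $mh-(m-1)x$. The Gauss equation gives

$$0<-\frac{y''}{y}\le k+mhx-(m-1)x^2. \tag{2}$$

For $m=2$ the right side equals $k+h^2-(x-h)^2$, and the bound follows. For $m\ge3$ the Gauss equation also gives

$$0<\frac{1-y'^2}{y^2}\le k+x^2.$$

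Hence $\omega\le G(x)$, where

$$G(x)=\bigl(k+mhx-(m-1)x^2\bigr)(k+x^2)^{(m-2)/2}.$$

Differentiation yields

$$G'(x)=m\,(h-x)\bigl(k+(m-1)x^2\bigr)(k+x^2)^{(m-4)/2}.$$

If $k>0$, the maximum of $G$ on $\mathbf R$ is at $x=h$. If $k\le0$, then (2) forces $x>0$, so that $x>\sqrt{-k}$. The interval $(\sqrt{-k},\infty)$ contains $h$, and the maximum of $G$ on it is again at $h$. In both cases $\omega\le G(h)=(h^2+k)^{m/2}$.

If equality holds in the lemma, then $\omega\equiv(h^2+k)^{m/2}$. At a point of the axis $\Sigma$ is umbilic, and $\omega$ tends to $(h^2+\sigma)^{m/2}$, where $\sigma$ is the ambient curvature of a tangent plane. Thus $\sigma=k$. ∎

**2.4. Theorem.** *On the ball $B(R)$, let $K$ be locally Lipschitz and equal to $k$ near $\rho=0$, and let $\rho^2(K-k)$ be nonincreasing. Then every relatively compact set $E$ of finite perimeter satisfies*

$$P(E)\ge I_k(|E|).$$

*Suppose further that $K$ is smooth and nonincreasing, that $|E|>0$, and, if $k>0$, that $|E|$ is less than the volume of a hemisphere. Then equality holds only if $E$ is a geodesic ball contained in $\{K=k\}$.*

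*Proof.* Mollifying $\rho^2(K-k)$ preserves the hypotheses on a slightly smaller ball, and the resulting metrics converge uniformly on compact sets. So we may assume that $K$ is smooth. By 2.1(2), the sectional curvature is at most $k$.

Suppose the inequality fails for some $E_0\subset B(R_0)$, $R_0<R$. Choose $\varepsilon>0$ so that $P(E_0)<J(|E_0|)$, where $J=(I_k-\varepsilon)_+$. The function $J$ is nondecreasing and has a finite Lipschitz constant $L$.

*Step 1: a minimizer.* Fix $R_0<R_1<R_2<R$. Subtract from $K$ a large multiple of a smooth nondecreasing function that vanishes exactly on $[0,R_0]$. The hypotheses and $E_0$ are unaffected. The spheres between $R_1$ and $R_2$ now have mean curvature $H(\rho)>L$.

By compactness and lower semicontinuity, the functional

$$\mathcal F(E)=P(E)-J(|E|)$$

has a minimizer $E$ among subsets of $\overline{B(R_2)}$, and $\mathcal F(E)<0$. The divergence theorem for the unit radial field on $E\setminus B(R_1)$ gives

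$$P(E)-P(E\cap B(R_1))\ \ge\ \int_{E\setminus B(R_1)}H. \tag{1}$$

Since $H>L$, minimality forces $E\subset\overline{B(R_1)}$ up to a null set. By Lemma 2.2 we may assume that $E=E^*$.

*Step 2: smoothness.* The set $E$ minimizes perimeter for its volume and stays away from $\partial B(R_2)$. By regularity theory [M2], $\partial E$ is smooth outside a closed set of dimension at most $n-8$, and it is smooth wherever a tangent cone is a hyperplane. In particular it is smooth if $m=1$.

Let $m\ge2$. Orbits of $O(m)$ off the axis have dimension $n-2$, so they contain no singular points. At a point of the axis, a tangent cone is area-minimizing and $O(m)$-invariant. Its link is a union of parallels of $\mathbf S^m$, each of them minimal, and so is the equator. Thus $\partial E$ is smooth everywhere.

Since $\mathcal F(E)<0$, we have $J(|E|)>0$. The first variation of $\mathcal F$ then shows that $\partial E$ has constant mean curvature

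$$mh=I_k'(|E|).$$

The slices of $E$ are caps about the positive axis, so $\rho$ attains its maximum on $\overline E$ at a point $p\in\partial E$ of that axis.

*Step 3: the area bound.* If $m\ge2$, apply Lemma 2.3 to the component of $\partial E$ through $p$. By 2.1(3), we get $P(E)\ge I_k(|E|)$.

Let $m=1$. Comparison with the centered circle through $p$ gives $h>0$. Hence $|E|$ is less than a hemisphere when $k>0$, and Gauss–Bonnet in the space form gives $hI_k(|E|)+k|E|=2\pi$. Filling a hole of $E$ would lower $\mathcal F$, so $E$ is a union of discs. Gauss–Bonnet on $E$ now gives

$$hP(E)+k|E|\ \ge\ hP(E)+\int_EK_{\rm rad}\ \ge\ 2\pi. \tag{2}$$

Again $P(E)\ge I_k(|E|)$. In every dimension this contradicts $\mathcal F(E)<0$, and the inequality is proved.

*Step 4: equality.* If $P(E)=I_k(|E|)$, then $E^*$ minimizes $P-I_k(|\cdot|)$ among relatively compact sets. Steps 2 and 3 apply to it, with equality throughout.

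For $m\ge2$, the planes tangent to $\partial E^*$ at $p$ are tangent to the centered sphere through $p$. Lemma 2.3 therefore gives $K(p)=k$. For $m=1$, equality in (2) gives $K_{\rm rad}=k$ on $E^*$. Since $K_{\rm rad}\le K\le k$, again $K(p)=k$.

So $K\equiv k$ on the closed centered ball through $p$, which contains $E$. The equality case of the isoperimetric inequality in space forms shows that $E$ is a geodesic ball. ∎

# 3. Isoperimetric Regions

**3.1. Definitions.** We return to the general warped product $M$ of 2.1. A *region* is a set of finite perimeter contained in some $B(R)$ with $R<\rho_+$. If $\rho_->0$, as for a horizon, we require a region also to contain a neighborhood of the inner end. If $\rho_-=0$, nothing more is required.

A *competitor* for $B=B(\rho_0)$ is a region $E$ with $|E\setminus B|=|B\setminus E|$. When $|B|$ is finite, this just says $|E|=|B|$. We say that $B$ *minimizes* if no competitor has less perimeter. Its boundary is *stable* if the second variation of area is nonnegative for volume-preserving deformations.

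**3.2. Comparison Theorem.** *Let $N$ be admissible, $B=B(\rho_0)$, and $k=K(\rho_0)$. Suppose that*

$$K\ge k\ \text{ inside }B,\qquad K_{\rm rad}\le k\ \text{ outside }B.$$

*Then $B$ minimizes. More precisely, define $v_0$ by $I_k(v_0)=P(B)$, and on $B$ put*

$$w=1-\sqrt{\frac{1-K\rho^2}{1-k\rho^2}}\ \in[0,1).$$

*Then every competitor $E$ satisfies*

$$P(E)\ \ge\ I_k\Bigl(v_0+\int_{B\setminus E}w\Bigr). \tag{1}$$

*Proof.* Symmetrization preserves the volume of every slice, so by Lemma 2.2 we may take $N=\mathbf S^m$.

Define $\widetilde K=k$ on $[0,\rho_0]$ and $\widetilde K=K$ on $[\rho_0,\rho_+)$. Since $k\rho_0^2<1$, formula 2.1(1) with $\widetilde K$ in place of $K$ defines a metric $\tilde g$ on the whole ball $\{0\le\rho<\rho_+\}$. The function $\rho^2(\widetilde K-k)$ vanishes up to $\rho_0$. Beyond $\rho_0$ its derivative is $2\rho(K_{\rm rad}-k)\le0$. Hence Theorem 2.4 applies to $\tilde g$.

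Let $\widetilde E$ and $\widetilde B$ be $E$ and $B$ with the core $\{\rho\le\rho_-\}$ adjoined. This creates no perimeter: either $E$ contains a neighborhood of the inner end, or the core is a single point. Because $\widetilde K\le K$, we have $\tilde g\le g$ on $M$, and so

$$P_{\tilde g}(\widetilde E)\le P(E). \tag{2}$$

In the metric $\tilde g$, the set $\widetilde B$ is a ball of the space form of curvature $k$, smaller than a hemisphere if $k>0$. Its boundary has area $P(B)$, so its volume is $v_0$. The volume element of $\tilde g$ is that of $g$ outside $B$, and $1-w$ times that of $g$ inside $B$. Therefore

$$|\widetilde E|_{\tilde g}=v_0+|E\setminus B|-\int_{B\setminus E}(1-w)=v_0+\int_{B\setminus E}w. \tag{3}$$

Theorem 2.4, together with (2) and (3), gives (1). Since $w\ge0$ and $I_k$ is nondecreasing, $B$ minimizes. ∎

**3.3. Theorem.** *Let $M=(a,b)\times_\varphi N$ with $\varphi'>0$ and $n\ge2$.*

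**A.** *If $N=\mathbf S^{n-1}$, the following are equivalent:*

*(i) every centered ball minimizes;*

*(ii) every centered sphere is stable;*

*(iii) $\varphi'^2-\varphi\varphi''\le1$, that is, $K$ is nonincreasing.*

**B.** *For every admissible $N$, (iii) implies (i).*

*Proof.* Assume (iii), and fix $\rho_0$. Inside $B(\rho_0)$ we have $K\ge K(\rho_0)$. Outside, 2.1(2) gives $K_{\rm rad}\le K\le K(\rho_0)$. Theorem 3.2 now gives (i). This proves B and the implication from (iii) to (i) in A.

Minimizers are stable, so (i) implies (ii).

Finally, for a normal variation $u$ of mean zero, the second variation of a centered sphere is

$$\int|\nabla u|^2-m\,\frac{\varphi'^2-\varphi\varphi''}{\varphi^2}\,u^2 .$$

The first nonzero eigenvalue of that sphere is $m/\varphi^2$. So (ii) is equivalent to (iii). ∎

**3.4. Theorem** (uniqueness). *Assume (iii), and let $N$ be admissible, $B=B(\rho_0)$, and $k=K(\rho_0)$.*

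**A.** *If $K>k$ throughout $B$, then $B$ is the only minimizer among its competitors, up to null sets.*

**B.** *Otherwise, suppose that $N=\mathbf S^m$. Then the minimizers are exactly the regions $E$ that contain $\{K>k\}$, are contained in $\{K\ge k\}$, and for which $\widetilde E$ is a geodesic ball of $\tilde g$ of volume $v_0$.*

Thus the only other minimizers come from translating $\partial B$ within a shell or ball of constant curvature.

*Proof.* Since $I_k'(v_0)>0$, inequality 3.2(1) forces a minimizer to contain $\{w>0\}=\{K>k\}$. This proves A.

In case B, the function $K$ is constant on an interval ending at $\rho_0$, so $\widetilde K$ is smooth and nonincreasing. A minimizer satisfies $|\widetilde E|_{\tilde g}=v_0$ and $P_{\tilde g}(\widetilde E)=I_k(v_0)$. The equality case of Theorem 2.4 gives the stated description.

Conversely, the boundary of such a region lies where $g=\tilde g$. So the region is a competitor with perimeter $P(B)$. ∎

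**3.5. Theorem** (deficit). *Assume (iii), and let $N$ be admissible. If $K'(\rho_0)<0$, there is a constant $c>0$ such that every competitor $E$ for $B=B(\rho_0)$ satisfies*

$$P(E)-P(B)\ \ge\ c\,\min\{1,\,|E\triangle B|^2\}.$$

*Proof.* Below, $c$ and $C$ denote positive constants independent of $E$. The hypotheses give $K-k\ge c(\rho_0-\rho)$ on $B$, and hence

$$w\ \ge\ \frac{(K-k)\rho^2}{2(1-k\rho^2)}\ \ge\ c\rho^2(\rho_0-\rho).$$

Where $w\le1/2$, the volume element of $g$ is at most twice that of $\tilde g$. So for $0<t\le1/2$,

$$|\{w<t\}|\le C(t^{n/2}+t)\le C_1t.$$

Let $\delta=|B\setminus E|=\frac12|E\triangle B|$, and take $t=\min\{1/2,\ \delta/(2C_1)\}$. Then $w\ge t$ on at least half of $B\setminus E$, so

$$\int_{B\setminus E}w\ \ge\ t\delta/2\ \ge\ c\min\{1,\delta^2\}.$$

Since $I_k$ is concave and nondecreasing with $I_k'(v_0)>0$, we have $I_k(v_0+x)-I_k(v_0)\ge c\min\{1,x\}$ for $x\ge0$. Now apply 3.2(1). ∎

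*Remarks.* Smooth perturbations of $\partial B$ show that the exponent $2$ cannot be lowered. For Schwarzschild space, compare the effective version of Bray's theorem in [EM].

Suppose that $I_N\ge\beta I_{\mathbf S^m}$ for some $\beta>1$. By [BBG], this holds for every closed $N$ of dimension $m\ge2$ with Ricci curvature at least $m-1$, other than the unit sphere. Rewrite the metric as $dr^2+(\varphi/\beta)^2(\beta^2g_N)$. The new link is admissible, and $K$ is replaced by $K+(\beta^2-1)/\varphi^2$, whose derivative is negative under (iii). So for such links, uniqueness and the deficit bound hold at every radius.

**3.6. Corollary.** *Let $M\subset\mathbf R^{n+1}$ be the graph of a convex function of $|x|$, smooth except possibly at its vertex. The caps about the vertex all minimize if and only if the curvature $\kappa_1$ of the meridians nowhere exceeds the principal curvature $\kappa_2$ along the parallels.*

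*Proof.* Here $\rho=|x|$, $K=\kappa_2^2$, $\kappa_2\ge0$, and $\rho\kappa_2'=\kappa_1-\kappa_2$. Apply Theorem 3.3A. ∎

**3.7. Polytopes.** A convex spherical polytope, solid or boundary, is admissible (see [M1, 1.1 and 3.11], and [CM] for the general singular Lévy–Gromov inequality). For a boundary we take $N$ to be the smooth part, since the singular set has codimension two and carries no perimeter. Theorem 3.3B thus applies to every warped product over such a polytope that satisfies (S) and $\varphi'>0$. The choice $\varphi=r$ recovers the theorem on cones in [M1]. The choices $\varphi=\sinh r$ and $\varphi=\sin r$ (for $r<\pi/2$) give the vertex cones of hyperbolic and spherical polytopes.

**3.8. Scalar curvature.** For a round link, 2.1(2) shows that the scalar curvature is

$$\mathrm{Scal}=m\,\rho^{-m}(\rho^nK)'.$$

When the center is smooth, $mnK(\rho)$ is therefore the average of $\mathrm{Scal}$ over $B(\rho)$ with respect to the measure $\rho^m\,d\rho$. Brendle's hypothesis [Bre] is that the scalar curvature be nonincreasing. Theorem 3.3 shows that the exact condition for isoperimetry is that this *average* be nonincreasing. In relativistic terms, the mean density inside a sphere must not increase with its radius.

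The second condition is strictly weaker. For example, let $K$ be smooth and nonincreasing, and let it take two different constant values on two intervals. On the outer interval $\mathrm{Scal}$ equals its own average. If $\mathrm{Scal}$ were nonincreasing, it would then be constant all the way to the center, and so would $K$.

**3.9. Densities.** Theorem 3.3 does not extend to arbitrary radial densities. The example below approximates the product of a Gaussian line and a sphere; compare the Gaussian slabs of [Mi].

Take $N=\mathbf S^m$ and a smooth concave $\varphi$ on $[0,\infty)$ with $\varphi=r$ on $[0,1/4]$, $\varphi'>0$, and $\varphi\to1$. Weight volume and perimeter by the density $A(r)/\varphi(r)^m$. With $H=(\log A)'$, the second variation of a centered sphere is a positive multiple of $\int|\nabla u|^2+H'u^2$. The sphere is therefore stable exactly when $H'\ge-m/\varphi^2$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(0,1/4]$ and to $1$ on $[1/2,\infty)$. For $T>5$, define $A$ by $A(T)=1$ and

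$$H=\frac mr+m\,\chi(r)\Bigl(T-r-\frac1r\Bigr).$$

The density is constant near the origin. On $(0,1]$ we have $H>0$ and $H'\ge-m/r^2\ge-m/\varphi^2$. On $[1,\infty)$ we have $H'=-m\ge-m/\varphi^2$. So all centered spheres are stable.

For $r\ge1$ we have $A=e^{-m(r-T)^2/2}$. As $T\to\infty$, the perimeter of the centered ball of half the total volume tends to $|\mathbf S^m|$. A half-space through the origin has the same volume, and its perimeter is

$$|\mathbf S^{m-1}|\int_0^\infty\frac A\varphi\,dr\ \longrightarrow\ |\mathbf S^{m-1}|\sqrt{2\pi/m}.$$

This limit is less than $|\mathbf S^m|$. Indeed, the integrals $W_j=\int_0^\pi\sin^jt\,dt$ satisfy $W_{m-1}>W_m$ and $W_{m-1}W_m=2\pi/m$, while $|\mathbf S^m|=W_{m-1}|\mathbf S^{m-1}|$. Hence for large $T$, the half-space, truncated at a large radius, has less perimeter than the centered ball of the same volume.

The metric is conformal to $\mathbf R^n$. The example can therefore be read as a pair of smooth radial densities for volume and perimeter on $\mathbf R^n$, for which the generalized conjecture as stated in [DH] fails.

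**3.10. Question.** *Let a closed rotationally symmetric sphere be symmetric about its equator, with $\varphi'>0$ from each pole to the equator. If all parallels are stable, is every isoperimetric region of least perimeter matched by one bounded by parallels?*

The proof of Theorem 3.2 does not answer this, because a competitor can gain volume near both poles.
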